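# Planar distance oracles by trimming paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Long and Pettie's time–space tradeoff for exact distance oracles in directed planar graphs, including its construction time. The oracle consists of static tables and binary decision trees. It uses no multiple-source shortest-path structure, no dynamic trees and no persistence. The proof also gives a better query time: with $n^{1+o(1)}$ space, queries take $\log^{1+o(1)}n$ time instead of $\log^{2+o(1)}n$.

## 1. Introduction

An exact distance oracle stores a graph so that the distance between any two vertices can be reported quickly. We work on a word RAM in which a length occupies one word and can be added, subtracted or compared in constant time. The notation $\tilde O$ hides powers of $\log n$.

### Previous results

Building on Cabello's planar Voronoi diagrams [2], Cohen-Addad, Dahlgaard and Wulff-Nilsen [5] obtained $O(\log n)$ query time with $O(n^{5/3})$ space. Gawrychowski, Mozes, Weimann and Wulff-Nilsen [10] reduced the space to $O(n^{3/2})$. Charalampopoulos, Gawrychowski, Mozes and Weimann [4] achieved $n^{1+o(1)}$ space with $n^{o(1)}$ query time.

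Long and Pettie [12, Theorem 1.1] proved that, for all $m,\kappa\ge1$, there is an oracle with

- space $O(m\kappa n^{1+1/m+1/\kappa})$,
- construction time $\tilde O(n^{3/2+1/m}+n^{1+1/m+1/\kappa})$, and
- query time $O(2^m\kappa\log^2n\log\log n)$.

The joint journal version [3] also gives $\log^{1+o(1)}n$ query time with $n^{4/3+o(1)}$ space. Mozes and Prigan [14] recently showed how to build the almost-linear-space oracles of [3, 12] in $n^{1+o(1)}$ time, keeping the same data structure.

That data structure is elaborate. It combines Voronoi diagrams of complements of regions, multiple-source shortest-path (MSSP) structures built on persistent Euler-tour trees, and persistent trees for laminar families of chords. Point location needs a long topological case analysis. Regions with several holes or non-simple boundaries need a further reduction.

### What is new

**Theorem 1.** *Let $G$ be an $n$-vertex weighted planar digraph with no negative cycle, and let $m,\kappa\ge1$. An exact distance oracle of size $O(m\kappa n^{1+1/m+1/\kappa})$ can be constructed in $\tilde O(n^{3/2+1/m}+n^{1+1/m+1/\kappa})$ time. It answers queries in time*
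$$O(2^{m/2}\kappa\log n+2^m).$$

The space and construction bounds are those of Long and Pettie, and the query bound is smaller for all $m$ and $\kappa$. So Theorem 1 contains their theorem. Three special cases are:

| Parameters | Space | Query time |
|---|---|---|
| $m=\kappa=\sqrt{\log\log n}$ | $n^{1+o(1)}$ | $\log^{1+o(1)}n$ |
| $m=\log n/\sqrt{\log\log n}$, $\kappa=\log n$ | $n\log^{2+o(1)}n$ | $n^{o(1)}$ |
| $m=\kappa=2/\varepsilon$, for fixed $\varepsilon\in(0,1]$ | $O(n^{1+\varepsilon})$ | $O(\log n)$ |

In the first two rows the construction time is $n^{3/2+o(1)}$, as in [12]. We do not match the faster construction of [14].

The main new ingredient is Lemma 3, which replaces the chord machinery. To decide on which side of a cycle a face lies, we count the cycle's crossings, modulo 2, with a fixed dual path to that face. Our cycles are made of shortest paths. As we descend through smaller and smaller pieces containing the face, we trim each path to the part between its first and last visit to the current piece. Unless the piece contains an end of the original path, what remains is a shortest path between two boundary vertices. There are few enough such paths to tabulate them all.

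We make two further simplifications. We search the cotree of a shortest-path tree of the whole graph instead of a Voronoi diagram, so holes play no role in the oracle (Lemma 4). We also advance from both ends of the query and finish with table lookups, which removes the last use of MSSP (Section 5).

### Ideas and results we use

The plan of moving the source across nested boundaries is from [4], as is the top-down search for a branching face in our construction. Point location by centroid search is from [10]. Narrowing the search to two candidates is from [12]. That paper also records the first and last boundary vertices of a path, for regions containing the *source*; we iterate this operation over the pieces containing the *target*. Our decomposition is a variant of recursive $r$-divisions [8, 11].

Beyond textbook facts, we use two classical results. The second is needed only for the construction time.

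**Theorem A** (Miller [13]). *Let a 2-connected plane graph have $q$ vertices, faces of size $O(1)$, and nonnegative face weights of total $W$, none exceeding $2W/3$. In $O(q)$ time one can find a simple cycle of length $O(\sqrt q)$ with weight at most $2W/3$ on each side.*

For a digraph $H$ and $U\subseteq V(H)$, the *distance clique* of $(H,U)$ is the complete digraph on $U$ whose arc lengths are the distances in $H$.

**Theorem B** (Fakcharoenphol and Rao [7]; see also [1, 9]).

*(a) Single-source distances in a planar digraph without negative cycles can be computed in $\tilde O(n)$ time.*

*(b) Let $H_1,H_2,\dots$ be plane digraphs with nonnegative lengths, possibly sharing vertices, and let $U_i$ be a nonempty set of vertices on $O(1)$ faces of $H_i$. After preprocessing each pair $(H_i,U_i)$ in $\tilde O(|H_i||U_i|)$ time, one can compute a shortest-path tree in the union of the distance cliques indexed by any set $I$ in $\tilde O(\sum_{i\in I}|U_i|)$ time.*

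## 2. Preliminaries

### Normalization

The following standard steps take $\tilde O(n)$ time. Assume $n\ge4$.

Delete loops, and keep only the shortest of parallel arcs. Add arcs until the underlying graph is a simple plane triangulation with both directions of every edge present. If $\Lambda$ is the sum of the absolute original lengths, give the new arcs length $2\Lambda+1$. A distance above $\Lambda$ then means "unreachable". Make all lengths nonnegative by using the distances from Theorem B(a) as vertex potentials.

Next make shortest paths unique, following [6]. Fix a face $f_0$ and a dual spanning tree. For an arc $a$, let $z(a)$ be the signed number of crossings of $a$ by the tree paths from $f_0$ to all faces. Around a simple cycle, $z$ sums to plus or minus the number of faces that the cycle separates from $f_0$, which is nonzero. Replace each length $\ell(a)$ by the triple $(\ell(a),1,z(a))$, ordered lexicographically. All lengths are now positive. Two different shortest paths with the same ends would contain two internally disjoint subpaths with the same ends and equal $z$-sums, which is impossible.

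Original distances can be recovered from the new ones in constant time. We write $d(a,b)$ for the new distance and $P_{ab}$ for the shortest path from $a$ to $b$.

### Pieces

We identify each undirected edge with its dual edge. A set $A$ of faces is *connected* if it induces a connected subgraph of the dual. We use the following notation.

- $V(A)$ is the set of vertices of faces in $A$.
- $\delta A$ is the set of edges with exactly one incident face in $A$.
- $\partial A$ is the set of vertices lying both on a face in $A$ and on a face outside $A$. These are the endpoints of the edges of $\delta A$.

A vertex of $V(A)\setminus\partial A$ is *interior* to $A$. All its faces are in $A$, and all its neighbours are in $V(A)$. It follows that:

> **(S)** A path from a vertex of a face in $A$ to a vertex of a face outside $A$ meets $\partial A$.

There are $2n-4$ faces. Put $L=\lceil\log_4(2n-4)\rceil$.

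**Lemma 2.** *In $\tilde O(n)$ time one can compute partitions $\mathcal R_0,\dots,\mathcal R_L$ of the faces into connected sets, called pieces, with the following properties.*

1. *$\mathcal R_L$ has a single piece. For $j\ge1$, each piece of $\mathcal R_j$ is the union of at most $\Delta$ pieces of $\mathcal R_{j-1}$, its children. Here $\Delta\ge2$ is an absolute constant.*
2. *Each $A\in\mathcal R_j$ has $|A|\le4^j$ and $|\delta A|=O(2^j)$.*
3. *$\sum_{A\in\mathcal R_j}|\delta A|=O(n/2^j)$.*

This is a routine consequence of Theorem A, and we prove it in Section 7. We call $j$ the *level*. The pieces of level 0 are the single faces. For every level $j$,
$$\sum_{A\in\mathcal R_j}|\partial A|^2=O(n).\tag{1}$$

## 3. Side tests by trimming

Choose a dual spanning tree $\Gamma$ in which every piece induces a subtree. It is built bottom-up: since a piece is connected, the trees of its children can be joined into a tree of the piece.

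For an edge set $X$ and a face $f$, define
$$\pi(X,f)=\bigl|X\cap\Gamma[f_0,f]\bigr|\bmod 2,$$
where $\Gamma[f_0,f]$ is the path from $f_0$ to $f$ in $\Gamma$. A path is treated as its set of undirected edges. All sums of parities are taken modulo 2.

The $\Gamma$-path between two faces of a piece stays within the piece. Hence:

> **(C)** If no edge of $X$ has both its faces in the piece $A$, then $\pi(X,f)$ is the same for all $f\in A$.

**Lemma 3 (trimming).** *For any family $\mathcal P$ of shortest paths, there is a table of size $O(\kappa n^{1/\kappa}(n+|\mathcal P|))$ with the following property. Given a pointer to $P\in\mathcal P$ and any face $f$, it returns $\pi(P,f)$ in $O(\kappa)$ time.*

*Proof.* For a shortest path $Q$ and a piece $B$, let $Q[B]$ be the subpath from the first to the last vertex of $Q$ in $V(B)$. It is empty if there is no such vertex. The path $Q[B]$ may leave $B$ many times, but it is a shortest path, so it is determined by its two ends.

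Every edge of $Q$ outside $Q[B]$ has an endpoint outside $V(B)$. By (C), there is therefore a bit $\beta(Q,B)$ such that
$$\pi(Q,f)=\beta(Q,B)+\pi(Q[B],f)\qquad\text{for all }f\in B.\tag{2}$$

Call a shortest path a *boundary path* of $B$ if it is empty or has both ends in $\partial B$. Since the neighbours of an interior vertex lie in $V(B)$, we have:

> $(*)$ If neither end of $Q$ is interior to $B$, then $Q[B]$ is a boundary path of $B$.

For a piece $A$, let $\mathcal P_A$ consist of all boundary paths of $A$ and all paths $P[A]$ with $P\in\mathcal P$. These families have two properties.

*They are closed under trimming.* Let $B$ be a descendant of $A$ and let $Q\in\mathcal P_A$. If $Q=P[A]$, then $Q[B]=P[B]$. If $Q$ is a boundary path of $A$, its ends are not interior to $B$, so $(*)$ applies. In both cases $Q[B]\in\mathcal P_B$.

*They are small.* A vertex is interior to at most one piece of each level. By $(*)$, each $P\in\mathcal P$ therefore contributes at most two non-boundary paths per level. With (1), this gives
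$$\sum_{A\in\mathcal R_j}|\mathcal P_A|=O(n+|\mathcal P|).$$

Let $h=\lceil(\log_\Delta n)/\kappa\rceil$. Keep only level $L$ and the levels divisible by $h$. There are $O(\kappa)$ kept levels. A piece of a kept level has at most $\Delta^h=O(n^{1/\kappa})$ descendants at the next kept level.

Create a record $(A,Q)$ for every kept piece $A$ and every $Q\in\mathcal P_A$. For each descendant $B$ of $A$ at the next kept level, the record holds the bit $\beta(Q,B)$ and a pointer to the record $(B,Q[B])$. A level-0 record $(\{f\},Q)$ holds $\pi(Q,f)$. Each kept piece also stores its nearest kept ancestor and its own position in that ancestor's records. The total size is as claimed.

To compute $\pi(P,f)$, list the $O(\kappa)$ kept pieces containing $f$. Start at the record of $P$ in the root, follow the pointers through these pieces, and add the bits. The sum is $\pi(P,f)$ by (2). ∎

We now turn parities into side tests. Let $T_s$ be the shortest-path tree from a vertex $s$. The edges outside $T_s$ form a spanning tree $T_s^*$ of the dual, the *cotree*. We root it at $f_0$. Its degrees are at most 3. For an edge $e=xy$ and a face $g$, put
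$$\sigma_s(e,g)=\pi(P_{sx},g)+\pi(P_{sy},g)+\pi(\{e\},g).$$
Then
$$\sigma_s(e,g)=1\iff e\text{ lies on the path from }f_0\text{ to }g\text{ in }T_s^*.\tag{3}$$

To see this, consider the symmetric difference of $P_{sx}$, $P_{sy}$ and $\{e\}$. If $e\in T_s$, it is empty. Otherwise it is the fundamental cycle of $e$, which consists of the edges between the two components of $T_s^*-e$. The path $\Gamma[f_0,g]$ uses an odd number of these edges exactly when $f_0$ and $g$ are in different components.

The term $\pi(\{e\},g)$ is an ancestor test in $\Gamma$, which takes constant time with preorder and postorder numbers. So if $P_{sx},P_{sy}\in\mathcal P$, we can evaluate $\sigma_s(e,g)$ for any $g$ in $O(\kappa)$ time.

## 4. Two candidates

Fix a vertex $s$ and a nonempty vertex set $S$. The *colour* of a vertex $v$ is the first vertex of $S$ on $P_{sv}$, or $\bot$ if there is none.

**Lemma 4.** *There is a binary decision tree with $O(|S|)$ nodes and depth $O(\log n)$ that does the following. Its input is a face $g$ and a vertex $v$ of $g$. Each internal node evaluates $\sigma_s(e,g)$ for an edge $e$ stored at that node. The output is a set of at most two colours that includes the colour of $v$.*

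*Proof.* The two ends of an edge of $T_s$ have the same colour, unless the edge enters a vertex of $S$. Mark both faces of each tree edge entering a vertex of $S$, and mark $f_0$. Then mark the lowest common ancestor in $T_s^*$ of every pair of marked faces. The marked set has size $O(|S|)$ and is closed under lowest common ancestors.

Delete from $T_s^*$ all edges incident to marked faces. Call the resulting $O(|S|)$ components *cells*. Each marked face is a cell by itself. Any other cell $K$ has one deleted edge $e_K$ going up. It has at most one deleted edge going down, since two would lead to marked faces whose lowest common ancestor lies in $K$.

We claim that every vertex of such a cell $K$ has the colour of an endpoint of $e_K$. Glue the triangles of $K$ along the cotree edges inside $K$. Since $K$ is a tree, this gives a triangulated polygon, whose perimeter traces a closed walk in $G$ through all of $V(K)$. The walk uses each of the at most two deleted edges once. All its other edges belong to $T_s$, and none of them enters a vertex of $S$, because $K$ has no marked face. Removing the deleted edges thus leaves at most two walks, each of a single colour and each containing an endpoint of $e_K$. This proves the claim.

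It remains to find the cell containing $g$. Contracting each cell of $T_s^*$ gives a tree of maximum degree 3. Such a tree with $q\ge2$ nodes has an edge whose removal leaves at most $3q/4$ nodes on each side. By (3), one test tells us on which side $g$ lies. Recursing on both sides gives the decision tree.

The leaf of an unmarked cell $K$ outputs the colours of the two ends of $e_K$. The leaf of a marked face stores the colours of its three vertices and outputs that of $v$. ∎

## 5. The oracle

Let $k=\lceil(\log_2n)/m\rceil$. We store the tree of pieces, the tree $\Gamma$, and three further parts.

1. **Decision trees.** Take each level $i$ divisible by $k$, each $A\in\mathcal R_i$, and each $s\in\partial A$. For each ancestor $A'$ of $A$ whose level $j$ satisfies $i<j\le\min(i+k,L-1)$, store the tree of Lemma 4 for $s$ and $S=\partial A'$. A colour $x\ne\bot$ at a leaf is stored as an index into $\partial A'$, together with $d(s,x)$.
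2. **Parity table.** Store the table of Lemma 3 for the paths $P_{sx},P_{sy}$ occurring in the tests $\sigma_s(xy,\cdot)$ of part 1. Each test has pointers to its two paths.
3. **Sibling distances.** For each ordered pair $A,B$ of sibling pieces, store $d(x,y)$ for all $x\in\partial A$ and $y\in\partial B$.

We store parts 1 and 2 a second time for the graph with all arcs reversed.

### Space

By Lemma 2, the decision trees for one level $i$ have total size
$$O(n/2^i)\cdot\sum_{j\le i+k}O(2^j)=O(n2^k)=O(n^{1+1/m}).$$
There are $O(\min(m,\log n))$ such levels. So part 1 has size $O(M)$, where
$$M=\min(m,\log n)\cdot n^{1+1/m}.$$

By Lemma 3, part 2 has size $O(\kappa n^{1/\kappa}M)$. By Lemma 2, part 3 has size $O(n)$ per level, and so $O(n\log n)$ in all. Since $\kappa n^{1/\kappa}\ge\ln n$, the total space is $O(m\kappa n^{1+1/m+1/\kappa})$.

### Query

Given $u$ and $v$, choose distinct faces $f$ and $g$ with $u$ on $f$ and $v$ on $g$. Let $A_j$ and $B_j$ be the level-$j$ pieces containing $f$ and $g$. Let $t$ be the highest level with $A_t\ne B_t$, so that $A_t$ and $B_t$ are siblings. Finding these pieces takes $O(\log n)$ time.

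For $0\le j\le t$, let $x_j$ be the first vertex of $P_{uv}$ in $\partial A_j$. Let $y_t$ be the last vertex of $P_{uv}$ in $\partial B_t$. These vertices exist by (S). We claim that
$$u=x_0,\ x_1,\ \dots,\ x_t,\ y_t,\ v\tag{4}$$
appear on $P_{uv}$ in this order, possibly with repetitions. Indeed, for $j<t$ the vertex $x_{j+1}$ lies on a face outside $A_j$. By (S), the prefix of $P_{uv}$ ending at $x_{j+1}$ meets $\partial A_j$, so it contains $x_j$. Likewise $y_t$ lies on a face outside $A_t$, so the prefix ending at $y_t$ contains $x_t$.

We move up through the levels $i=0,k,2k,\dots$, finishing at $t$. At level $i$ we hold a list of pairs $(s,\omega)$ with this invariant:

> Every pair has $s\in\partial A_i$ and $\omega\ge d(u,s)$, and one of the pairs is $(x_i,d(u,x_i))$.

At level 0 the list consists of $(u,0)$. To advance from level $i$ to level $j=\min(i+k,t)$, process each pair $(s,\omega)$ as follows. Run the decision tree for $s$ and $\partial A_j$ on the input $(g,v)$. Replace the pair by the pairs $(x,\omega+d(s,x))$, where $x$ ranges over the output colours other than $\bot$.

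The inequalities persist by the triangle inequality. By (4), $x_j$ is the first vertex of $\partial A_j$ on $P_{x_iv}$. So for $s=x_i$ the colour of $v$ is $x_j$, and the new list contains $(x_j,d(u,x_j))$. Thus the invariant holds at level $t$.

Now run the same procedure from $v$ in the reversed graph. It gives a list of pairs $(y,\omega')$ with $y\in\partial B_t$ and $\omega'\ge d(y,v)$, one of which is $(y_t,d(y_t,v))$. Using part 3, return
$$\min\ \bigl(\omega+d(x,y)+\omega'\bigr)$$
over all $(x,\omega)$ in the first list and all $(y,\omega')$ in the second. Every term is at least $d(u,v)$. By (4), the term given by the two distinguished pairs equals $d(u,v)$.

### Query time

We have $t\le L-1<(1+\log_2n)/2$. So each of the two searches takes $\lceil t/k\rceil\le m/2+2$ steps, and each step at most doubles the list. We therefore run $O(2^{m/2})$ decision trees, each in $O(\kappa\log n)$ time. The final minimum has $O(2^m)$ terms.

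This proves the space and query bounds of Theorem 1.

## 6. Construction

We build all three parts with one operation, which we call a *probe*.

**Lemma 5.** *After $\tilde O(n^{3/2})$ preprocessing, the following takes $\tilde O(\sqrt n)$ time. Given vertices $a,b$, a face $f$ and a piece $A$, compute for every $x\in\partial A\cup\{b\}$ the values $d(a,x)$, $d(x,b)$ and $\pi(P_{ax},f)$, and the last edge of $P_{ax}$ if there is one.*

*Proof. Preprocessing.* For a piece $D$, let $G_D$ be the subgraph formed by the edges of its faces. The siblings of $D$ and of its ancestors form $O(\log n)$ *outer pieces*, which partition the faces outside $D$. No edge of $G_D$ has both its faces in an outer piece. This has two consequences.

- Each outer piece, being connected, lies within one face of $G_D$. So $\partial D$ lies on $O(\log n)$ faces of $G_D$. The distance clique of $(G_D,\partial D)$ is then the union of $O(\log^2n)$ distance cliques, one for each pair of these faces. We preprocess these for Theorem B(b), in both arc directions.
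- By (C), the parity $\pi(Q,\cdot)$ of any path $Q$ in $G_D$ is constant on each outer piece.

Run Dijkstra's algorithm in $G_D$ from every vertex of $\partial D$. With each arc of the clique, store the last edge of the corresponding path and its parity for each outer piece. If $D$ is a single face, also store the parity for that face. The parities are obtained by summing down the Dijkstra trees.

The time for $D$ is $\tilde O(|D||\partial D|)$. The total is $\sum_j\tilde O(4^j\cdot n/2^j)=\tilde O(n^{3/2})$.

*Answering a probe.* Let $F$ consist of $f$, a face at $a$, a face at $b$, and a face of $A$. Starting from the root, repeatedly replace each piece of positive level that meets $F$ by its children. The result is a partition $\mathcal K$ of the faces with $O(1)$ pieces per level. Hence $\sum_{D\in\mathcal K}|\partial D|=O(\sqrt n)$.

Each face of $F$ is a member of $\mathcal K$ by itself, and $A$ is a union of members. So the set $U=\bigcup_{D\in\mathcal K}\partial D$ contains $a$, $b$ and $\partial A$.

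Consider any path between two vertices of $U$. Assign each of its edges to a member of $\mathcal K$ containing one of that edge's faces, and cut the path wherever the member changes. Each part lies in some $G_D$ and has both ends in $\partial D$. Hence the union of the distance cliques of the members of $\mathcal K$ has the same distances on $U$ as $G$.

Apply Theorem B(b) to this union, forward from $a$ and backward from $b$. This gives the distances. By uniqueness of shortest paths, the tree path from $a$ to $x$ expands to $P_{ax}$. The last edge of $P_{ax}$ is stored with the last arc of that tree path. Every member of $\mathcal K$ either equals $\{f\}$ or has $f$ in one of its outer pieces, so the parity for $f$ is stored with every arc. Summing down the tree gives all the values $\pi(P_{ax},f)$. ∎

A vertex $x$ lies on $P_{ab}$ exactly when $d(a,x)+d(x,b)=d(a,b)$. So a probe lists the vertices of $\partial A$ on $P_{ab}$, ordered by $d(a,x)$. Consequently, one probe gives any of the following:

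- the colour of $b$ for source $a$ and $S=\partial A$;
- the ends of $P_{ab}[A]$ (the first is $a$ if $a\in V(A)$, and otherwise the first listed vertex; the last is symmetric);
- the values $\sigma_a(e,f)$ for all $e\in\delta A$.

**Lemma 6.** *Given a vertex $s$ and faces $f,g$, the lowest common ancestor $w$ of $f$ and $g$ in $T_s^*$ can be found with $O(\log n)$ probes.*

*Proof.* Let $Y$ be the set of edges $e$ with $\sigma_s(e,f)=1$ or $\sigma_s(e,g)=1$. By (3), $Y$ is the edge-disjoint union of the three cotree paths from $w$ to $f_0$, $f$ and $g$. A dual path uses an odd number of edges of $\delta A$ exactly when it has just one end in $A$. Therefore, for every piece $A$,
$$|Y\cap\delta A|\equiv[w\in A]+[f_0\in A]+[f\in A]+[g\in A]\pmod2.$$
Two probes compute the left side, and so decide whether $w\in A$. Descend from the root to $\{w\}$, testing at most $\Delta$ children at each level. ∎

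**Part 1.** We build the decision tree for $s$ and $S=\partial A'$ with $\tilde O(|S|)$ probes.

First note that we can navigate $T_s^*$ without constructing it. By (3), the parent edge of a face $g\ne f_0$ is its unique edge $e$ with $\sigma_s(e,g)=1$. So $O(1)$ probes give the parent and children of a face. Lemma 6 gives ancestor tests. It also lets us compare two faces in the preorder of $T_s^*$, with children ordered by face number: find their lowest common ancestor and, if it is neither of them, find which of its children lies above each.

Now follow the proof of Lemma 4.

1. One probe gives the edges of $T_s$ entering vertices of $S$, and hence the initially marked faces.
2. Sort these faces in preorder, and mark the lowest common ancestor of each consecutive pair. In any rooted tree this yields the closure under lowest common ancestors.
3. The top faces of the cells are the marked faces and their children. Sort these in preorder. A scan with a stack and ancestor tests finds each one's nearest proper ancestor among them. This gives the tree of cells, whose edges are the parent edges of the top faces.
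4. Split this tree recursively to form the decision tree. Obtain the colours and distances at each leaf with $O(1)$ probes.

In all, part 1 takes $\tilde O(M)$ probes.

**Part 2.** First build the table of Lemma 3 with $h=1$, from the root downwards. It has $\tilde O(M)$ records, each with $O(1)$ entries. Keep the records in a search tree, keyed by the piece and the ends of the path. For a record $(A,Q)$ and a child $B$ of $A$, one probe gives $Q[B]$. Two more give
$$\beta(Q,B)=\pi(Q,f)+\pi(Q[B],f),$$
using any one face $f\in B$. A level-0 record takes one probe.

Each entry of the table for general $h$ is then obtained by following $O(\log n)$ pointers in this first table and adding the bits. So part 2 takes $\tilde O(M)$ probes and $\tilde O(n^{1/\kappa}M)$ further time.

**Part 3.** Each of the $O(n\log n)$ distances takes one probe.

Since $M=\tilde O(n^{1+1/m})$, the total construction time is $\tilde O(n^{3/2+1/m}+n^{1+1/m+1/\kappa})$. The auxiliary structures are then discarded. To complete the proof of Theorem 1, it remains only to prove Lemma 2.

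## 7. Proof of Lemma 2

**Splitting a connected set.** We first show the following, for an absolute constant $c\ge3$.

> Let $A$ be a connected set of faces with nonnegative weights of total $W>0$, each at most $W/4$. In linear time, $A$ can be split into two connected sets, each of weight at least $W/4$, with at most $c\sqrt{|A|}$ edges between them.

Let $H$ be the subgraph of the dual induced by $A$. Its degrees are at most 3. If some bridge of $H$ has weight at least $W/4$ on both sides, cut it.

Otherwise, direct every bridge towards its heavier side, and take a 2-edge-connected component $K$ with no outgoing bridge. Each bridge at $K$ cuts off weight less than $W/4$. Move that weight to the bridge's endpoint in $K$.

The component $K$ is not a single node, since that node would have weight less than $W/4+3W/4$. So each node of $K$ meets at most one bridge and now weighs at most $W/2$. Also, $K$ is 2-connected, because it is bridgeless and has maximum degree 3.

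Take the plane dual of $K$ and subdivide each edge once. This graph is simple and 2-connected. Its faces have size at most 6 and correspond to the nodes of $K$. The simple cycle given by Theorem A corresponds to a minimal edge cut of $K$ with $O(\sqrt{|A|})$ edges. Both sides of a minimal cut are connected, and here each weighs at least $W/3$. Reattaching the parts beyond the bridges completes the split.

With unit weights the conclusion also holds when $|A|\in\{2,3\}$, since then any split into two connected sets works.

**Building the levels.** Put $\lambda=32c$. We maintain $|A|\le4^j$ and $|\delta A|\le\lambda2^j$ for all $A\in\mathcal R_j$. Both hold for $j=L$. We obtain $\mathcal R_j$ from $\mathcal R_{j+1}$ in two phases.

1. While some set has more than $4^j$ faces, split it with unit weights. This recursion has depth at most 5, since $(3/4)^5<1/4$. Afterwards every set $A$ still has $|\delta A|=O(2^j)$.
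2. While some set $A$ has $|\delta A|>\lambda2^j$, split it, weighting each face by its number of edges in $\delta A$. These weights are at most $3\le\lambda/4$, so the split is possible. Each part $A'$ satisfies
$$\tfrac14|\delta A|\le|\delta A'|\le\tfrac34|\delta A|+c2^j\le\tfrac{25}{32}|\delta A|.$$
So this recursion also has constant depth.

This proves properties 1 and 2. Each level takes $O(n)$ time.

**Total boundary.** Let $b_j=\sum_{A\in\mathcal R_j}|\delta A|$, so that $b_L=0$.

Only $O(n/4^j)$ pieces of $\mathcal R_{j+1}$ are large enough to be split in phase 1. So that phase increases the total boundary by $O(n/2^j)$.

Every set created in phase 2 has more than $\lambda2^j/4$ boundary edges. The number of splits in that phase is at most the number of such sets in $\mathcal R_j$, and hence at most $4b_j/(\lambda2^j)$. Each split adds at most $2c2^j$ to the total boundary. So phase 2 adds at most $8cb_j/\lambda=b_j/4$.

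Thus $b_j\le b_{j+1}+O(n/2^j)+b_j/4$, which rearranges to
$$2^jb_j\le\tfrac23\cdot2^{j+1}b_{j+1}+O(n).$$
By downward induction, $2^jb_j=O(n)$. This proves property 3 and completes the proofs of Lemma 2 and Theorem 1. ∎
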